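\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ord}{\operatorname{ord}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Approximations to Dirichlet $L$-values at $2$]{Uniform approximation exponents for Dirichlet $L$-values at $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Catalan's constant is one of the values $L(2,\chi)$ with $\chi$ an odd Dirichlet character. We bound how well such values can be simultaneously approximated by elements of the field of character values, with exponents that do not depend on the conductor. For every large prime $p$, the values of conductor $p$ or $3p$ have exponent at most $5.5$ over $\Q(\zeta_{p-1})$; when $p\equiv1\pmod 3$, conductor $p$ alone suffices. Allowing a suitable fixed cofactor in the conductor brings the exponent down to $1+\varepsilon$, which is optimal up to $\varepsilon$. We prove similar bounds for all large powers of a fixed prime, and for Hurwitz zeta values of every large denominator.
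\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context and the statement of the results}
Eskandari \cite{Es} measures a sequence of rational approximations $p_n/q_n$ to a real number by its exponent index, the supremum of the $\kappa$ for which the error is eventually at most $q_n^{-\kappa}$. He constructs approximations of index at least $0.62$ to Catalan's constant $G=L(2,\chi_{-4})$. The problem behind that work, the irrationality of $G$, has since been solved by OpenAI \cite{OAI}. Calegari, Dimitrov and Tang \cite{CDT} had earlier solved it for $L(2,\chi_{-3})$.

These are the first two of the numbers $L(2,\chi)$ with $\chi$ odd. This paper concerns the rest of the family, and asks how large an exponent of approximation can be. A finite upper bound is a quantitative form of irrationality. As $\chi$ is usually not real, the natural approximants are elements of the field of character values, and the degree of this field can be proportional to the conductor.

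Let $K\subset\CC$ be a number field not contained in $\R$. For $\beta\in K^d$ put
\[
H(\beta):=\Big(\prod_{\sigma:K\to\CC}\max_i(1,|\sigma\beta_i|)\ \prod_{\mathfrak p}\max_i(1,|\beta_i|_{\mathfrak p})\Big)^{1/2},
\qquad |x|_{\mathfrak p}:=(N\mathfrak p)^{-\ord_{\mathfrak p}x}.
\]
For $\theta\in\CC^d$, with $\|\cdot\|$ the maximum norm, the \emph{exponent of $\theta$ over $K$} is
\begin{equation}\label{eq:kappa}
\kappa_K(\theta):=\inf\big\{\kappa\ge0:\ \text{for some $c_0>0$, }\ \|\theta-\beta\|\ge c_0H(\beta)^{-\kappa}\ \text{ for all }\beta\in K^d\big\}.
\end{equation}
The square root in $H$ accounts for the two conjugate embeddings at which $\beta$ is close to its target. For $K=\Q$ one omits it, and \eqref{eq:kappa} is then the largest exponent index that an irrational number $\theta$ admits. If $\theta\in K^d$ then $\kappa_K(\theta)=\infty$. For the fields below one always has $\kappa_K(\theta)\ge1$ (see Remark (1) in \S\ref{sec:remarks}).

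For a prime $p$ and an even integer $M$ prime to $p$, let $\mathbf L(p,M)$ be the tuple of the numbers $L(2,\chi)$, where $\chi$ runs over the odd primitive characters whose conductor is divisible by $p$ and divides $Mp$. Thus $M=2$ gives conductor $p$, and $M=6$ gives conductors $p$ and $3p$. Write $\zeta_w=\exp(2\pi i/w)$.

\begin{thm}\label{thm:primes}
Let $K$ be the field generated by the values of the characters modulo $Mp$, so that $K=\Q(\zeta_{p-1})$ for $M=2$ and $M=6$.
\begin{enumerate}
\item[(a)] For every sufficiently large prime $p$ we have $\kappa_K(\mathbf L(p,6))\le5.5$.
\item[(b)] Let $0<\delta<1$ and $\varepsilon>0$. For every sufficiently large prime $p$ with $\varphi(p-1)\le\delta p/2$,
\[
\kappa_K(\mathbf L(p,2))\le\frac1{1-\sqrt\delta}+\varepsilon .
\]
In particular $\kappa_K(\mathbf L(p,2))\le5.5$ for every sufficiently large prime $p\equiv1\pmod3$.
\item[(c)] For every $\varepsilon>0$ there is an even $M$ such that $1\le\kappa_K(\mathbf L(p,M))\le1+\varepsilon$ for every sufficiently large prime $p$.
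\end{enumerate}
\end{thm}

By (a), every large prime $p$ has an odd primitive character $\chi$ of conductor $p$ or $3p$ with $L(2,\chi)\notin\Q(\chi)$. The next theorem treats prime power conductors. For $\ell=2$, this is the tower that begins with $G$.

\begin{thm}\label{thm:tower}
Let $\ell$ be a prime and let $m$ be sufficiently large. The tuple of the numbers $L(2,\chi)$, with $\chi$ odd and primitive of conductor $\ell^m$, has exponent at most $15.5$ over the field generated by the values of the characters modulo $\ell^m$.
\end{thm}

For the Hurwitz zeta function we obtain a statement with no condition on the shape of the modulus.

\begin{thm}\label{thm:hurwitz}
For every sufficiently large integer $q$, the tuple of the numbers
\[
\zeta(2,a/q)-\zeta(2,1-a/q),\qquad 0<a<q,
\]
has exponent at most $7.5$ over $\Q(\zeta_q)$.
\end{thm}

These are statements about tuples. They give no bound for a prescribed character, and in particular no new bound for $G$ itself.

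\subsection{Idea of the construction}
We work with the meromorphic function
\begin{equation}\label{eq:F}
F(x):=\zeta(2,x)-\zeta(2,1-x)=\sum_{l\le0}\frac1{(x-l)^2}-\sum_{l\ge1}\frac1{(x-l)^2},
\qquad F(x+1)=F(x)-\frac2{x^2},
\end{equation}
for which $F(1/4)=16G$. Approximations in $K$ to the $L$-values of modulus $t$ give approximations to $F$ at about $N=tn$ points of $t^{-1}\Z\cap[0,n)$. We evaluate about $N$ functions built from translates of $F$ at these points and apply the product formula to the determinant.

Clearing the denominators of the partial sums of \eqref{eq:F} costs about $t^{2n}$ per row at each embedding of $K$. The total logarithmic cost is thus of order $[K:\Q]Nn\log t$. When $[K:\Q]$ is of order $t$, the determinant has to be as small as $\exp(-c_1N^2\log t)$, with a specific constant $c_1$. For this the functions should have few poles in a disc whose radius exceeds $n$ by a power of $t$, which limits the number of translates. On the other hand, polynomial multipliers of degree larger than $n$ are too expensive, so we need more than $t$ functions that are independent over the polynomials.

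The roots of unity in $K$ reconcile the two demands. If $\zeta_w\in K$ with $w$ of order $t$, then $Z(x)=\exp(2\pi i\,tx/w)$ has bounded exponential type, and its values on $t^{-1}\Z$ are roots of unity in $K$, which cost nothing arithmetically. About $\sqrt t$ powers of $Z$ and about $\sqrt t$ translates of $F$ supply enough functions, and allow a disc of radius about $n\sqrt t$. If $Z$ has period $1$, it can also cancel the poles of $F$. In that case there is a further saving at the primes dividing $t$.

\subsection{Further context and related work}
For a fixed character and growing weight, see Rivoal and Zudilin \cite{RZ}, Fischler \cite{Fi}, and Kumar and Tosi \cite{KT}. The closest earlier result in fixed weight that we know is due to Lai and Li \cite{LL}: the numbers in Theorem \ref{thm:hurwitz} span a $\Q$-space of dimension at least $(1/\log2-o(1))\log q$. This shows that they do not all lie in a field of smaller degree than that, whereas our fields have degree up to $q/2$.

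The algebraic independence of all non-critical Dirichlet $L$-values has recently been announced under the name of arithmetic tensor geometry. It is quoted as an external input in \cite[Input 4.4]{Xi} and \cite[\S A.1]{CM}. We have not verified that theorem and do not use it. It would contain the qualitative consequences of our results, such as $L(2,\chi)\notin\Q(\chi)$. The statement quoted there is qualitative, and it does not imply that any of the exponents above is finite.

Our determinants are interpolation determinants in the sense of Laurent \cite{La}, used as in Schneider's method. Determinants of linear forms also drive the criteria of Zudilin \cite{Zu} and Brown \cite{Br}, Fauzan's proof that $\zeta(5)$ is irrational (see the account in \cite{FLSZ}), and \cite{OAI}. Products like \eqref{eq:W} below are standard, and occur in the rational functions of \cite{LL}. Our non-vanishing argument is a version of Shidlovsky's lemma for difference equations; compare \cite[\S5]{FLSZ}. What we add is the use of the roots of unity of $K$ just described, and the saving of Lemma \ref{lem:diff}.

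\section{Construction of the determinants}\label{sec:construction}

All three theorems will follow from one proposition. Its \emph{data} are:
\begin{itemize}
\item a positive integer $t$, a rational number $\nu>0$, and the function $Z(x):=\exp(2\pi i\nu x)$;
\item a number field $K\subset\CC$, not contained in $\R$, with $Z(1/t)\in K$;
\item a subset $X$ of $[0,1)\cap t^{-1}\Z$;
\item a number $c\in\{1,2\}$ and $cr$ distinct points of $[0,1)\cap t^{-1}\Z$ outside $X$, written $a_1,\dots,a_r$ and, if $c=2$, also $b_1,\dots,b_r$.
\end{itemize}
Set
\[
g_s(x):=\begin{cases}F(x-a_s)&(c=1),\\ F(x-a_s)-F(x-b_s)&(c=2),\end{cases}
\qquad
\theta:=\big(g_s(\xi)\big)_{1\le s\le r,\ \xi\in X}.
\]

\begin{prop}\label{prop}
Fix $C\ge1$, $0<\delta<1$ and $\kappa>1/(1-\sqrt\delta)$. Let $t$ be sufficiently large in terms of these. Suppose that $\nu\le C$ and $|X|\ge t/C$, and that one of the following holds.
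\begin{enumerate}
\item[(A)] $r=\lceil\sqrt t\,\log t\rceil$ and $4c\,[K:\Q]\le\delta|X|$.
\item[(B)] $r=\lceil t/\log t\rceil$ and $(2c-\frac12)[K:\Q]\le\delta|X|$; moreover $\nu\in\Z$, and $Z(a_s)=Z(b_s)$ for all $s$ if $c=2$.
\end{enumerate}
Then $\kappa_K(\theta)\le\kappa$.
\end{prop}

The proof occupies \S\S\ref{sec:construction}--\ref{sec:upper}. It uses the following parameters.
\[
\begin{array}{c|cccc}
 & J & S_s & \lambda & \gamma\\ \hline
\text{(A)} & \lceil\sqrt t\,\rceil & 1 & 1/2 & 2c\\
\text{(B)} & \lceil(\log t)^2\rceil & (Z-Z(a_s))^2 & 1 & 2c-1/2
\end{array}
\]
In both cases the hypothesis on the degree reads
\begin{equation}\label{eq:degree}
\gamma\,[K:\Q]\le\delta\lambda|X| .
\end{equation}

Throughout, $n$ is an integer that is sufficiently large in terms of the data. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $t\to\infty$ with $C,\delta$ fixed, and are uniform in such $n$. The symbol $O_*(1)$ denotes a bound depending only on the data. Neither these bounds nor the threshold for $n$ depend on the approximation $\beta$ introduced below. Put
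\[
\mathcal X:=X+\{0,1,\dots,n-1\},\quad T:=|\mathcal X|=n|X|,\quad
I:=\Big\lfloor\Big(1-\frac1{\log t}\Big)\frac T{rJ}\Big\rfloor,\quad N:=rJI .
\]
Since $rJ\ge t\log t$, we have $I\le n/\log t$. Also $N=(1-o(1))T$.

Let $L_n$ be the least common multiple of $1,\dots,n$, and let $\Pi_n:=\prod_{\ell\mid t}\ell^{\ord_\ell(n!)}$, the product being over primes. Define
\begin{equation}\label{eq:W}
W(y):=t^n\,\Pi_nL_n\binom yn,\qquad
U_s(x):=\begin{cases}W(x-a_s)^2&(c=1),\\ W(x-a_s)^2\,W(x-b_s)^2&(c=2).\end{cases}
\end{equation}
Our $N$ functions are
\begin{equation}\label{eq:Phi}
\Phi_{s,j,k}(x):=\binom{tx}{k}Z(x)^jS_s(x)\,U_s(x)\,g_s(x),
\qquad 1\le s\le r,\ \ 0\le j<J,\ \ 0\le k<I .
\end{equation}

Now let $\beta=(\beta_{s,\xi})$ be any tuple of elements of $K$, indexed like $\theta$. For $\xi\in X$ and $x\in\xi+\Z$ put
\[
\varrho_s(x):=g_s(x)-g_s(\xi),\qquad \widetilde g_s(x):=\beta_{s,\xi}+\varrho_s(x).
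\]
By \eqref{eq:F}, $\varrho_s(x)$ is rational. Let $\widetilde\Phi_{s,j,k}(x)\in K$ be \eqref{eq:Phi} with $\widetilde g_s$ in place of $g_s$.

\begin{lem}\label{lem:rank}
For every $\beta$, the $N\times T$ matrix $\big(\widetilde\Phi_{s,j,k}(x)\big)_{x\in\mathcal X}$ has rank $N$.
\end{lem}

We prove this in the next section. Granting it, we choose $N$ columns whose determinant $\Delta\in K$ is nonzero.

\section{Non-vanishing}

Fix a positive integer $h$ with $\nu h\in\Z$, so that $Z$ has period $h$. Let $z,Y_1,\dots,Y_r$ be indeterminates, and view $S_s$ as a polynomial in $z$. Let $\mathcal M$ be the $\CC(x)$-vector space with basis
\[
z^jS_sY_s\quad(1\le s\le r,\ 0\le j<J),\qquad z^j\quad(0\le j\le J+1),
\]
and let $\mathcal M_0$ be the span of the $z^j$. The substitution
\[
\tau:\quad x\mapsto x+h,\qquad z\mapsto z,\qquad Y_s\mapsto Y_s+g_s(x+h)-g_s(x)
\]
acts on $\mathcal M$, because $g_s(x+h)-g_s(x)$ is a rational function. Suppose that the coefficients of $v\in\mathcal M$ are regular at a point $x\in X+\Z$. Let $v[x]$ be the number obtained by evaluating them there and replacing $z$ by $Z(x)$ and $Y_s$ by $\widetilde g_s(x)$. Then $(\tau v)[x]=v[x+h]$.

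\begin{lem}\label{lem:stable}
Every nonzero subspace $V\subset\mathcal M$ with $\tau V\subset V$ contains a nonzero element of $\CC[z]$.
\end{lem}

\begin{proof}
A subspace of $\CC(x)^d$ that is stable under $x\mapsto x+h$ is spanned by constant vectors. Indeed, the shift fixes its reduced echelon basis, and periodic rational functions are constant. This applies to subspaces of $\mathcal M_0$ and of $\mathcal M/\mathcal M_0$, so we are done if $V\cap\mathcal M_0\ne0$.

Suppose that $V\cap\mathcal M_0=0$. Some $w\in V$ has a nonzero constant image in $\mathcal M/\mathcal M_0$, and then $\tau w-w\in V\cap\mathcal M_0=0$. Write
\[
w=\sum_jz^j\Big(\sum_s\alpha_{s,j}Y_s+f_j(x)\Big),\qquad f_j\in\CC(x),
\]
with constants $\alpha_{s,j}$ that are not all zero. The equation $\tau w=w$ says that each meromorphic function $\sum_s\alpha_{s,j}g_s+f_j$ has period $h$. By \eqref{eq:F}, the coefficient of its double pole at $a_s+mh$ is $-\alpha_{s,j}$ for large positive $m$ and $\alpha_{s,j}$ for large negative $m$. Hence every $\alpha_{s,j}$ vanishes, a contradiction.
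\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rank}]
A linear relation among the rows gives a nonzero element
\[
v=\sum_{s,j}P_{s,j}(x)\,U_s(x)\,z^jS_sY_s,\qquad P_{s,j}\in\CC[x],\quad\deg P_{s,j}<I,
\]
with $v[x]=0$ for all $x\in\mathcal X$. Let $V$ be the span of $v,\tau v,\tau^2v,\dots$, and let $d$ be its dimension. Then $d=O_*(1)$, and $v,\dots,\tau^{d-1}v$ is a basis of $V$.

Take coordinates in the basis of $\mathcal M$ formed by the $U_sz^jS_sY_s$ and the $z^j$. For $m<d$, the ratio $U_s(x+mh)/U_s(x)$ is a quotient of polynomials of degree $O_*(1)$, since
\[
\frac{W(y+mh)}{W(y)}=\prod_{l=1}^{mh}\frac{y+l}{y-n+l}.
\]
The same holds for $g_s(x+mh)-g_s(x)$, and neither function has a pole on $X+\Z$. So there is a nonzero polynomial $Q$ of degree $O_*(1)$ such that the coordinates of the $Q\,\tau^mv$ ($m<d$) are polynomials. The first $rJ$ coordinates have degree at most $I+O_*(1)$. The other $J+2$ have degree at most $I+2cn+O_*(1)$. Therefore a nonzero $d\times d$ minor $D(x)$ of the coordinate matrix satisfies
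\[
\deg D\le N+(J+2)(I+2cn)+O_*(1).
\]

By Lemma \ref{lem:stable}, $V$ contains a nonzero $P\in\CC[z]$, and $\deg P\le J+1$. By Cramer's rule, $DP$ is a combination of the $Q\,\tau^mv$ ($m<d$) with coefficients in $\CC[x]$. Evaluating gives
\[
D(x)\,P(Z(x))=0\qquad\text{for all }x\in\mathcal X\text{ with }x<n-dh .
\]
The function $P(Z(x))$ has at most $(J+1)(\nu n+1)$ zeros in $[0,n)$. Thus
\[
T\le\deg D+(J+1)(\nu n+1)+O_*(1)\le\Big(1-\frac1{\log t}\Big)T+O(n\sqrt t\,)+O_*(1).
\]
Since $T\ge nt/C$, this is impossible when $t$, and then $n$, are large.
\end{proof}

\section{Lower bound for $\Delta$}

Fix $\xi\in X$, let $a$ be one of the points $a_s,b_s$, and put $y_0=\xi-a\in t^{-1}\Z\setminus\Z$. For $0\le m<n$ and $y=y_0+m$, equation \eqref{eq:F} gives
\begin{equation}\label{eq:psi}
F(y)-F(y_0)=-2\psi(m),\qquad \psi(m):=\sum_{l=0}^{m-1}\frac1{(y_0+l)^2}=\sum_{l=1}^{m}\frac1{(y-l)^2}.
\end{equation}

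\begin{lem}\label{lem:int}
For $x\in\mathcal X$, the numbers $U_s(x)$ and $U_s(x)\varrho_s(x)$ are integers.
\end{lem}

\begin{proof}
By \eqref{eq:psi} it suffices to show that $W(y)$ and $W(y)/(y-l)$ are integers for $0\le l<n$. We have
\begin{equation}\label{eq:Wprod}
W(y)=\frac{\Pi_nL_n}{n!}\prod_{l=0}^{n-1}(ty-tl),
\end{equation}
and the first factor is integral at the primes dividing $t$. This settles those primes. At any other prime, $y$ is integral, hence so are its binomial coefficients. It remains to note that
\[
\frac1{y-l}\binom yn=\binom yl\binom{y-l-1}{n-l-1}\int_0^1u^l(1-u)^{n-l-1}\,du,
\]
and that the integral lies in $L_n^{-1}\Z$.
\end{proof}

The next lemma gives the extra saving in case (B). We write $\nabla f(m)=f(m+1)-f(m)$.

\begin{lem}\label{lem:diff}
Let $f(m)$ be either $U_s(\xi+m)$ or $U_s(\xi+m)\varrho_s(\xi+m)$. Then $t^\mu$ divides $\nabla^\mu f(m)$ whenever $m,\mu\ge0$ and $m+\mu<n$.
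\end{lem}

\begin{proof}
Fix a prime $\ell\mid t$. For $e\ge1$, let $\mathcal D_e$ be the set of functions $\{0,\dots,n-1\}\to\Z_\ell$ whose differences of each order $\mu$ are divisible by $\ell^{e\mu}$. By the Leibniz rule for differences, $\mathcal D_e$ is a ring. It contains every power series in $\ell^em$ with coefficients in $\Z_\ell$. As only orders $\mu<n$ occur, it also contains every function divisible by $\ell^{en}$, and it contains $\ell^{e'n}\mathcal D_{e-e'}$ for $0\le e'<e$.

Take $e=\ord_\ell t$. By \eqref{eq:Wprod}, the function $W=W(y_0+m)$ lies in $\mathcal D_e$. It is therefore enough to prove that $W^2\psi\in\mathcal D_e$. Put $e'=\ord_\ell(ty_0)$.

If $e'\ge e$, then \eqref{eq:Wprod} shows that each $W(y)/(y-l)$ is divisible by $\ell^{en}$. Hence so is $W^2\psi$.

If $e'<e$, then $w=1/y_0$ has valuation $e-e'\ge1$. Since $ty-tl=ty_0(1+wm-wl)$, we have $W\in\ell^{e'n}\mathcal D_{e-e'}$. Moreover $\psi(0)=0$ and $\nabla\psi(m)=w^2(1+wm)^{-2}$, so $\psi\in\mathcal D_{e-e'}$. Thus $W^2\psi\in\ell^{e'n}\mathcal D_{e-e'}\subset\mathcal D_e$.
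\end{proof}

By Lemma \ref{lem:int}, every entry of $\Delta$ has the form $A\beta_{s,\xi}+A'$ with $A,A'$ algebraic integers of $K$. We claim that at every prime $\mathfrak p$ of $K$,
\begin{equation}\label{eq:finite}
|\Delta|_{\mathfrak p}\le|t|_{\mathfrak p}^{\Omega}\,\max_{s,\xi}(1,|\beta_{s,\xi}|_{\mathfrak p})^N,
\qquad\text{where }\ \Omega\ge(2c-\gamma-o(1))Nn
\end{equation}
and $\Omega$ does not depend on $\mathfrak p$. In case (A) this holds with $\Omega=0$.

In case (B), the factor $Z^jS_s$ is constant on $\xi+\Z$, and $\binom{t(\xi+m)}k$ is an integer-valued polynomial in $m$ of degree less than $I$. By Lemma \ref{lem:diff}, the Leibniz rule and Newton's interpolation formula, the column indexed by $\xi+m$ equals
\[
\sum_{\mu=0}^{n-1}\binom m\mu t^{\mu-I}\,\mathbf v_{\xi,\mu},
\]
where the entries of the vectors $\mathbf v_{\xi,\mu}$ again have the form $A\beta_{s,\xi}+A'$ with $A,A'$ integral. Expand $\Delta$ by multilinearity. Terms in which some $\mathbf v_{\xi,\mu}$ is repeated vanish. So if $n_\xi$ columns of $\Delta$ lie in $\xi+\Z$, we may take
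\[
\Omega=\sum_{\xi\in X}\frac{n_\xi(n_\xi-1)}2-IN\ge\frac{N^2}{2|X|}-\frac N2-IN=\Big(\frac12-o(1)\Big)Nn .
\]
This proves \eqref{eq:finite}.

We turn to the Archimedean places. Chebyshev's bound gives $L_n=e^{O(n)}$. Since $t$ has $o(\log t)$ prime factors,
\[
\log\Pi_n\le n\sum_{\ell\mid t}\frac{\log\ell}{\ell-1}=o(n\log t).
\]
For $-1<y<n$ we have $|\binom yn|=e^{O(n)}$. For complex $x$ with $|x|\le tn$, and $k\le n/\log t$,
\begin{equation}\label{eq:binom}
\Big|\binom{tx}k\Big|\le\frac{(2t^2n)^k}{k!}\le(2et^2\log t)^{n/\log t}=e^{O(n)}.
\end{equation}
Finally, for $x\in\mathcal X$ the number $Z(x)$ is a root of unity and $\varrho_s(x)=O(t^2)$. Thus all conjugates of the coefficients $A,A'$ of the entries of $\Delta$ are at most $t^{(2c+o(1))n}$ in absolute value. For every embedding $\sigma$ of $K$, it follows that
\[
|\sigma\Delta|\le t^{(2c+o(1))Nn}\max_{s,\xi}(1,|\sigma\beta_{s,\xi}|)^N .
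\]

Use this at all embeddings other than the given one and its complex conjugate, and use \eqref{eq:finite} at the finite places. As $\Delta\ne0$, the product formula gives
\[
0\le2\log|\Delta|+2N\log H(\beta)+(\gamma+o(1))[K:\Q]\,Nn\log t .
\]
In view of \eqref{eq:degree},
\begin{equation}\label{eq:lower}
\frac1N\log|\Delta|\ge-\log H(\beta)-\Big(\frac{\delta\lambda}2+o(1)\Big)T\log t .
\end{equation}

\section{Upper bound for $\Delta$}\label{sec:upper}

Choose $R\in(2t)^{-1}+t^{-1}\Z$ within distance $1$ of
\[
\frac{n\sqrt t}{(\log t)^2}\quad\text{in case (A)},\qquad\frac{nt}{(\log t)^3}\quad\text{in case (B)} .
\]
Then $\Lambda:=\log(R/n)=(\lambda-o(1))\log t$.

Every point of the circle $|x|=R$ is at distance at least $1/(2t)$ from $t^{-1}\Z$, so $g_s=O(t^2)$ there. On the same circle, $|Z|\le e^{2\pi\nu R}$ and $|U_s|\le e^{O(n\log t)}$. Together with \eqref{eq:binom}, this gives a number $B\ge1$ with
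\[
\log B=O(JR+n\log t)=o(T)
\]
that bounds every function \eqref{eq:Phi} on the circle. We may take $B$ also to bound these functions on $\mathcal X$, and the coefficients $A$ of the entries of $\Delta$.

In case (A), the functions \eqref{eq:Phi} together have at most $cr(2R+1)$ poles inside the circle, each of order at most $2$. Their principal parts therefore span a space of dimension $\rho\le2cr(2R+1)=o(T)$. In case (B), $S_s$ has a double zero at every pole of $g_s$. The functions are then entire, and we put $\rho=0$.

Let $\Phi$ be one of the functions and let $x\in\mathcal X$. Subtracting from $\Phi(x)$ its principal parts inside the circle leaves
\[
\frac1{2\pi i}\int_{|u|=R}\frac{\Phi(u)\,du}{u-x}=\sum_{m\ge0}\phi_mx^m,\qquad|\phi_m|\le BR^{-m}.
\]
The terms with $m\ge\mu$ contribute at most $2Be^{-\mu\Lambda}$. Now set
\begin{equation}\label{eq:E}
E=E_n:=\sqrt\delta\,\lambda\,T\log t,\qquad\text{and assume that}\quad\|\theta-\beta\|\le e^{-E}.
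\end{equation}
Then $|\widetilde\Phi(x)-\Phi(x)|\le Be^{-E}$ on $\mathcal X$. For each $\mu\ge0$, the matrix of $\Delta$ thus differs entrywise by at most $3Be^{-\min(\mu\Lambda,E)}$ from a matrix of rank at most $\rho+\mu$. Its $(\rho+\mu+1)$-th largest singular value is therefore at most $3NB\,e^{-\min(\mu\Lambda,E)}$. All its singular values are at most $2NB$. Multiplying them, we get
\[
\begin{split}
\log|\Delta|&\le N\log(3NB)-\sum_{\mu=0}^{N-\rho-1}\min(\mu\Lambda,E)\\
&\le N\log(3NB)-(N-\rho)E+\frac{E^2}{2\Lambda}+E .
\end{split}
\]
Here $E/(N\Lambda)=\sqrt\delta+o(1)$, so
\begin{equation}\label{eq:upper}
\frac1N\log|\Delta|\le-\Big(1-\frac{\sqrt\delta}2-o(1)\Big)E .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop}]
The last term of \eqref{eq:lower} is $(\sqrt\delta/2+o(1))E$. Comparing with \eqref{eq:upper}, we see that the assumption in \eqref{eq:E} forces $\log H(\beta)\ge(1-\sqrt\delta-o(1))E$. So if $t$ is large, there is an $n_0$ depending only on the data such that, for all $n\ge n_0$ and all $\beta$,
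\[
\|\theta-\beta\|\le e^{-E_n}\quad\Longrightarrow\quad\kappa\log H(\beta)\ge E_n .
\]
Given $\beta$, take the least $n\ge n_0$ with $E_n>\kappa\log H(\beta)$. Since $E_n$ is proportional to $n$, we have $E_n\le\kappa\log H(\beta)+O_*(1)$. Hence $\|\theta-\beta\|>e^{-E_n}\ge c_0H(\beta)^{-\kappa}$, with $c_0>0$ depending only on the data.
\end{proof}

\section{Proofs of Theorems \ref{thm:primes}--\ref{thm:hurwitz}}

Suppose that every coordinate of $\theta$ is a $K$-linear combination of $1$ and the coordinates of a tuple $\mathbf L$. The same combinations turn an approximation to $\mathbf L$ into an approximation to $\theta$. This multiplies the error and the height by at most constant factors, so
\begin{equation}\label{eq:mono}
\kappa_K(\mathbf L)\le\kappa_K(\theta).
\end{equation}
For $q\ge3$ and any integer $u$ prime to $q$, orthogonality of characters and \eqref{eq:F} give
\begin{equation}\label{eq:char}
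F(u/q)\equiv\frac{2q^2}{\varphi(q)}\sum_{\substack{\chi\bmod q\\ \chi(-1)=-1}}\overline\chi(u)\,L(2,\chi)\pmod\Q .
\end{equation}
Each $L(2,\chi)$ here is a $\Q(\chi)$-multiple of the $L$-value of the primitive character that induces $\chi$.

\begin{proof}[Proof of Theorem \ref{thm:primes}]
Fix $M$, and take $t=Mp$ and $\nu=t/(p-1)$. Then $Z(1/t)=\zeta_{p-1}\in K$. We use case (A).

For parts (a) and (c), take $c=2$, $a_s=(2s-2)/p$ and $b_s=(2s-1)/p$. Let $X$ consist of the $\xi\in[0,1)\cap t^{-1}\Z$ such that no $\xi-a_s$ or $\xi-b_s$ lies in $M^{-1}\Z$. Then $|X|=t-2rM=(1-o(1))Mp$. For $\xi\in X$ we have, in lowest terms,
\[
\xi-a_s=\frac u{dp},\qquad\xi-b_s=\frac{u-d}{dp},\qquad\text{with }d\mid M .
\]
A character modulo $dp$ whose conductor is prime to $p$ takes the same value at $u$ and at $u-d$. By \eqref{eq:char}, $g_s(\xi)$ is therefore a $K$-linear combination of $1$ and the coordinates of $\mathbf L(p,M)$.

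Since $K\subset\Q(\zeta_{p-1},\zeta_{\varphi(M)})$ and $\varphi(p-1)<p/2$,
\[
\frac{4c\,[K:\Q]}{|X|}\le\frac{4\varphi(\varphi(M))}M+o(1).
\]
For $M=6$ the right side is $2/3+o(1)$, and $1/(1-\sqrt{2/3})=3+\sqrt6<5.5$. Proposition \ref{prop} and \eqref{eq:mono} give (a). If $M$ is the product of sufficiently many of the first primes, then $\varphi(M)/M$ is as small as we please. This gives the upper bound in (c). The lower bound is Remark (1) below.

For part (b), take $M=2$, $c=1$ and $a_s=(s-1)/p$. Let $X$ consist of the $\xi\in[0,1)\cap t^{-1}\Z$ such that no $\xi-a_s$ lies in $\frac12\Z$. Each $\xi-a_s$ has denominator $p$ or $2p$, and every odd character to either modulus has conductor $p$. So \eqref{eq:mono} applies to $\mathbf L(p,2)$. Moreover
\[
\frac{4c\,[K:\Q]}{|X|}=\frac{4\varphi(p-1)}{2p-2r}\le\delta+o(1),
\]
and Proposition \ref{prop} applies with any number slightly larger than $\delta$. If $p\equiv1\pmod3$, then $\varphi(p-1)<p/3$ and we may take $\delta=2/3$.
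\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Put $q=\ell^m$, $t=\operatorname{lcm}(2,q)$ and $\nu=2\ell$. The field $K$ is $\Q(\zeta_{\varphi(q)})$ for odd $\ell$ and $\Q(\zeta_{q/4})$ for $\ell=2$. In both cases it contains $Z(1/t)$. We use case (B) with
\[
c=2,\qquad a_s=\frac{\ell(s-1)}q,\qquad b_s=a_s+\frac1\ell .
\]
These are distinct points of $[0,1)$ because $r\le q/\ell^2$ for large $m$, and $Z(a_s)=Z(b_s)$.

Let $X$ consist of the $\xi\in[0,1)\cap t^{-1}\Z$ whose denominator is divisible by $q$. Then $|X|$ is $2\varphi(q)$ for odd $\ell$ and $q/2$ for $\ell=2$. In both cases $[K:\Q]\le|X|/4$, so we may take $\delta=7/8$.

For $\xi\in X$, the fractions $\xi-a_s$ and $\xi-b_s$ have the same denominator, which is $q$ or $t$, and their numerators are congruent modulo $q/\ell$. By \eqref{eq:char}, only characters of conductor $q$ contribute to $g_s(\xi)$. The theorem follows from Proposition \ref{prop} and \eqref{eq:mono}, since $1/(1-\sqrt{7/8})=8+2\sqrt{14}<15.5$.
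\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hurwitz}]
Put $t=\operatorname{lcm}(2,q)$, so that $K=\Q(\zeta_q)=\Q(\zeta_t)$ has degree at most $t/2$. For $y\in t^{-1}\Z\setminus\Z$, the number $F(y)$ is a rational combination of $1$ and the $F(a/q)$ with $0<a<q$. This follows from \eqref{eq:F} and, when $q$ is odd, from $F(1/2)=0$ and the duplication formula $F(y)+F(y+\frac12)=4F(2y)$.

We use case (B) with $\nu=1$, $c=1$ and $a_s=(s-1)/t$, and let $X$ consist of the other $t-r$ points of $[0,1)\cap t^{-1}\Z$. Then $\frac32[K:\Q]/|X|\le3/4+o(1)$. Since $1/(1-\sqrt{3/4})=4+2\sqrt3<7.5$, Proposition \ref{prop} and \eqref{eq:mono} finish the proof.
\end{proof}

\section{Remarks}\label{sec:remarks}

(1) We check that $\kappa_K(\theta)\ge1$ whenever $K$ has at least two Archimedean places. By Dirichlet's unit theorem, there is a unit $u$ with $|u|>1$ whose absolute value is less than $1$ at all the other Archimedean places. The ring of integers is a lattice in $K\otimes\R$. So for each $m\ge1$ there is a tuple $\alpha$ of integers of $K$ for which $\|\alpha-u^m\theta\|$, and the size of $\alpha$ at the other Archimedean places, are bounded independently of $m$. Then $\beta=\alpha/u^m$ satisfies $\|\theta-\beta\|\ll|u|^{-m}$ and $H(\beta)\ll|u|^m$.
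\medskip\par
(2) In case (B), the saving of Lemma \ref{lem:diff} is essential. Without it, $\gamma$ would be $2c$. The value of $\delta$ would then be $1$ for the conductors $2^m$ in Theorem \ref{thm:tower}, and would tend to $1$ for prime $q$ in Theorem \ref{thm:hurwitz}. The saving is not available for Theorem \ref{thm:primes}, where $Z$ is not constant on the classes modulo $1$.
\medskip\par
(3) We have not been able to remove the conductor $3p$ from Theorem \ref{thm:primes}(a) for all large primes. Part (b) does so as soon as $\varphi(p-1)/p$ is bounded away from $1/2$, for instance when $p\equiv1$ modulo any fixed odd prime. When $(p-1)/2$ is prime, the leading terms of the arithmetic and analytic estimates for conductor $p$ balance exactly, and our argument gives no conclusion.

\end{document}
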